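\documentclass[11pt]{amsart}
\usepackage[a4paper, total={6.5in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfx}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathfrak H}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gl}{gl}

\title{Cusp forms in the pure cohomology of $\mathcal M_{g,n}$}
\author{Claude}
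\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cusp form for $\SL_2(\Z)$ contributes to the pure cohomology of a symplectic local system on $\M_g$ in degree $2g-1$, for every $g\geq 2$. In particular, for all $g\geq 9$ the space $\M_{g,10}$ has pure cohomology of odd degree, and its Chow ring has uncountable dimension.
\end{abstract}

\maketitle

\section{Introduction}

We write $\M_{g,n}$ for the moduli stack of smooth complex curves of genus $g$ with $n$ marked points. For $g\geq3$, the known results on its rational cohomology include the following.
\begin{itemize}
\item The cohomology has been determined for $\M_{3,n}$ with $n\leq 3$ \cite{Loo,BT,Tom07,BW}, for $\M_4$ \cite{Tom}, for $\M_{4,1}$ \cite{WZ} and for $\M_5$ \cite{BW}. In each case it is of Tate type.
\item In the stable range it is generated by tautological classes \cite{MW}.
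\item Loci of double covers give non-tautological algebraic classes \cite{GP,vZ,ACC}. These are again of Tate type.
\item Cusp forms appear in genus $3$ \cite{BFG}, and in the weight $11$ part of compactly supported cohomology in large genus \cite{PW}. In large genus the dual classes have very high weight and do not extend to $\overline{\M}_{g,n}$.
\end{itemize}
In this paper we construct classes which are not of Tate type and which do extend to $\overline{\M}_{g,n}$. They exist in every genus, need only a bounded number of marked points, and lie $g-2$ degrees below the middle dimension.

Let $\V$ be the local system of first cohomology groups on $\M_g$ or on $\A_g$. On $\A_1$ we denote it by $\E$. For $a\geq b\geq0$ let $\V_{a,b}$ be the irreducible symplectic local system of highest weight $(a,b,0,\dots,0)$, regarded as a variation of Hodge structure of weight $a+b$.

\begin{dfx}
Let $\mathbb W$ be a variation of Hodge structure of weight $w$ on a smooth stack $X$. The \emph{pure part} of $H^i(X;\mathbb W)$ is $W_{i+w}H^i(X;\mathbb W)$. We denote by $\mathsf S_k$ the pure part of $H^1(\A_1;\Sym^{k-2}\E)$, and by $s_k$ the dimension of the space $S_k$ of cusp forms of weight $k$ for $\SL_2(\Z)$.
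\end{dfx}

By the Eichler--Shimura isomorphism, $\mathsf S_k$ has dimension $2s_k$ and Hodge types $(k-1,0)$ and $(0,k-1)$. The pure part of $H^\bullet(\M_{g,n};\Q)$ is the image of $H^\bullet(\overline{\M}_{g,n};\Q)$.

\begin{thm}\label{thm:main}
Let $g\geq2$ and $a\geq b\geq0$. Suppose that $n=a+b$ is even and that $s=s_{2g+n}\geq2$. Then the Hodge structure
$$\mathsf S_{a-b+2}(1-g-b)^{\oplus(s-1)}$$
embeds in the pure part of $H^{2g-1}(\M_g;\V_{a,b})$, and in the pure part of $H^{2g+n-1}(\M_{g,n};\Q)$.
\end{thm}

Recall that $s_l\geq2$ for $l=24$ and for all even $l\geq28$. Thus, given $g$ and $k$, the theorem applies to $\mathsf S_k$ as soon as $b$ is large, and one can take $b=0$ if $g\geq9$. For example, $H^{2g+9}(\M_{g,10};\Q)$ contains at least $g/6-O(1)$ copies of $\mathsf S_{12}(1-g)$. In genus $4$ we find $\mathsf S_{12}(-6)\subset H^7(\M_4;\V_{13,3})$.

For $g=2$ the multiplicity can be compared with \cite[Theorem 2.1]{Pet}, by which the endoscopic part of $H^3_c(\A_2;\V_{a,b})$ consists of $s_{a+b+4}$ copies of $\mathsf S_{a-b+2}(-b-1)$. We will see that one copy is supported on the locus of products.

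Wong and Zheng \cite{WZ} use the Chow--K\"unneth generation property to identify the rational Chow ring $A^\bullet(\M_{4,1})$ with the even cohomology. Both the property and the identification fail in the following range.

\begin{cor}\label{cor:chow}
Let $g\geq2$, $n\geq10$ and $2g+n\geq24$, with $(g,n)\neq(8,10),(8,11)$. Then $\M_{g,n}$ has non-zero pure cohomology of odd degree, it does not have the Chow--K\"unneth generation property, and $A^\bullet(\M_{g,n})$ has uncountable dimension over $\Q$.
\end{cor}

The classes come from covers of curves of genus $1$. Let $\B_d$ be the stack of degree $d$ maps $\pi\colon C\to G$, where $C$ and $G$ are smooth of genus $g$ and $1$. It is smooth of dimension $2g-2$, and it has maps
$$\M_g\xleftarrow{\ \nu\ }\B_d\xrightarrow{\ e\ }\A_1,$$
where $\nu$ is finite and $e$ records the Jacobian of $G$. Pullback along $\pi$ is a map $e^*\E\to\nu^*\V$. Let $\mathsf H_n$ be the pure part of $H^1(\A_1;\E^{\otimes n})$. We obtain morphisms of Hodge structures
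$$\beta_d=\nu_*\circ(\pi^*)^{\otimes n}\circ e^*\colon\ \mathsf H_n(1-g)\longrightarrow H^{2g-1}(\M_g;\V^{\otimes n}).$$
From now on we usually omit Tate twists.

Let $\omega$ denote the symplectic class in $\V^{\otimes2}$ or in $\E^{\otimes2}$. Let $\V^{\langle n\rangle}$ be the quotient of $\V^{\otimes n}$ by all insertions of $\omega$, and write $\bar\beta_d$ for the map with values in $H^{2g-1}(\M_g;\V^{\langle n\rangle})$ induced by $\beta_d$. If $\varrho_\lambda$ is the irreducible $\mathfrak S_n$-representation attached to $\lambda$, then Weyl's construction gives
\begin{equation}\label{eq:weyl}
\mathsf H_n=\bigoplus_{a+b=n,\ a\geq b}\mathsf S_{a-b+2}(-b)\otimes\varrho_{a,b},
\qquad
\V^{\langle n\rangle}=\bigoplus_{\lambda\vdash n,\ \ell(\lambda)\leq g}\V_\lambda\otimes\varrho_\lambda .
\end{equation}
There is also a natural map $\iota\colon H^i(\M_g;\V^{\otimes n})\to H^{i+n}(\M_{g,n};\Q)$. It is recalled in Section 2, along with some lemmas on representations and modular forms. Sections 3 and 4 prove the next two statements.

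\begin{thm}\label{thm:two}
Let $g=2$, let $N$ be even and let $s=s_{N+4}\geq2$. Then the map
$$\mathsf H_N^{\oplus(s-1)}\longrightarrow H^3(\M_2;\V^{\langle N\rangle}),\qquad (f_2,\dots,f_s)\longmapsto\sum_{d=2}^s\bar\beta_d(f_d)$$
is injective.
\end{thm}

\begin{thm}\label{thm:nodes}
Let $g\geq2$, let $n>0$ be even, and put $N=n+2g-4$. Let $f_d\in\mathsf H_n$ be finitely many classes such that
$$\sum_d\bar\beta_d(f_d)=0\quad\text{on }\M_g\qquad\text{or}\qquad\sum_d\iota\beta_d(f_d)=0\quad\text{on }\M_{g,n}.$$
Then $\sum_d\bar\beta_d(f_d\otimes\omega^{\otimes(g-2)})=0$ in $H^3(\M_2;\V^{\langle N\rangle})$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $n>0$. Put $N=n+2g-4$, so that $s_{N+4}=s$. Tensoring with $\omega^{\otimes(g-2)}$ is a split injection of local systems, so it embeds $\mathsf H_n$ in $\mathsf H_N$. By Theorems \ref{thm:two} and \ref{thm:nodes}, both $\sum_{d=2}^s\bar\beta_d$ and $\sum_{d=2}^s\iota\beta_d$ are injective on $\mathsf H_n(1-g)^{\oplus(s-1)}$. This Hodge structure has weight $2g+n-1$, so the images lie in the pure parts. The maps $\bar\beta_d$ are $\mathfrak S_n$-equivariant, and we conclude by taking the $\varrho_{a,b}$-isotypic part in \eqref{eq:weyl}.
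\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chow}]
The map $H^\bullet(\M_{g,m};\Q)\to H^\bullet(\M_{g,m+1};\Q)$ is injective. Indeed, the logarithmic canonical bundle of the universal curve is trivialized along the marked sections. Its first Chern class therefore lifts to a class on $\M_{g,m+1}$ with proper support over $\M_{g,m}$, and this class has non-zero degree on the fibres.

Take $m=24-2g$ if $g\leq7$, $m=12$ if $g=8$, and $m=10$ if $g\geq9$. Then $10\leq m\leq n$ and $s_{2g+m}\geq2$. Let $f\in\mathsf H_m\otimes\C$ be the product of the class of the cusp form of weight $12$ with $\omega^{\otimes(m-10)/2}$. By the previous proof, $\iota\beta_2(f)$ pulls back to a non-zero pure class $\alpha$ of odd degree on $\M_{g,n}$. The Chow--K\"unneth generation property would force all pure classes to be algebraic \cite[Lemma 4.3]{CLP}, so it fails.

For the last claim we use the argument of Bloch and Srinivas \cite{BS}. Let $X$ be a smooth projective compactification of the tenth fibre power of the universal elliptic curve with level $3$ structure. The cusp form gives a holomorphic $11$-form $\eta$ on $X$, and $\omega$ is represented by a divisor class. By formula \eqref{eq:ev} below, $\alpha=\Gamma_*\eta$ for a cycle $\Gamma$ on $X\times\M_{g,n}$.

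Suppose that $A^\bullet(\M_{g,n})$ is countable. Choose a countable algebraically closed subfield $K\subset\C$ over which $X$, $\Gamma$ and representatives of all classes in $A^\bullet(\M_{g,n})$ are defined. The fibre of $\Gamma$ over a $K$-generic point of $X$ is rationally equivalent to a cycle $Z$ defined over $K$. Hence $\Gamma-X\times Z$ is equivalent to a cycle supported over a divisor of $X$. Such a cycle annihilates $\eta$, because $\eta$ is a form of top degree, and so does $X\times Z$. This contradicts $\alpha\neq0$.
\end{proof}

\begin{rem}
The cycles $\nu_*[\B_d]$ without coefficients have been much studied, see \cite{GP,vZ,Lia}, and \cite{GGI} for their modularity. The idea of raising the genus by gluing conjugate points is taken from \cite{GP,vZ,ACC}. There the cycle is detected by holomorphic forms on a product of two moduli spaces, whereas we use endoscopic classes on a single component of genus $2$.

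That the locus of products and its Hecke translates generate the generic endoscopic cohomology of Siegel threefolds was proved by Lemma \cite{Lem} for constant coefficients and by Sweeting \cite{Swe} for $\V_{a,0}$. Each node raises both $a$ and $b$ by one, so we need all $b$. Section 3 gives a direct proof in level one. It caps a non-compact cycle at the boundary, in the manner of \cite{HZ,FM}, and uses a commutation relation of Eichler type, as in \cite{Yos}.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} is a lower bound. We do not determine the whole cohomology of any new moduli space, and $\M_{4,2}$ and $\M_6$ remain open. The construction also gives nothing for $n<10$, and in particular nothing for $\M_g$ with constant coefficients.
\end{rem}

\section{Preliminaries}

We collect the facts about weights, representations and modular forms which are needed later.

\subsection{Pure cohomology}

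Let $X$ be a smooth Deligne--Mumford stack and let $D_1,\dots,D_m$ be smooth divisors in $X$. By Deligne's theory of weights \cite{Del74}, the sequence
\begin{equation}\label{eq:pure}
\bigoplus_iW_{j-2}H^{j-2}(D_i;\Q)\longrightarrow W_jH^j(X;\Q)\longrightarrow W_jH^j\Big(X\setminus\bigcup_iD_i;\Q\Big)\longrightarrow0
\end{equation}
is exact. The first arrow is the sum of the Gysin maps.

Let $\mathcal J\to X$ be an abelian scheme with first cohomology $\V$. Then $H^i(X;\V^{\otimes n})$ is canonically the summand of $H^{i+n}(\mathcal J^n;\Q)$ on which multiplication by an integer $m$ on any one factor acts by $m$, see \cite{DM}. This identification is compatible with cup products, with homomorphisms of abelian schemes, and with Gysin maps on the base. It shows that \eqref{eq:pure} also holds with symplectic coefficients.

For the universal Jacobian, we define $\iota$ by pulling back along
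$$\M_{g,n}\longrightarrow\mathcal J^n,\qquad(C,x_1,\dots,x_n)\longmapsto\big((2g-2)x_j-K_C\big)_j.$$
Let $\mathcal E\to\A_1$ be the universal elliptic curve. On $\B_d\times_{\M_g}\M_{g,n}$ the norm of $\pi$ gives a map to $\mathcal E^n$,
$$\ev=\big(\Nm((2g-2)x_j-K_C)\big)_j.$$
If we regard $f\in\mathsf H_n$ as a class in $H^{n+1}(\mathcal E^n;\Q)$, the compatibilities above give
\begin{equation}\label{eq:ev}
\iota\beta_d(f)=\nu_*\ev^*f.
\end{equation}

\subsection{Representations with two rows}\label{ss:rep}

Fix $a\geq b\geq0$ with $a+b$ even, and put
$$k=a-b+2,\qquad l=a+b+4=k+2b+2.$$
Define $P(x,y)=\sum_{i=0}^bp_ix^iy^{b-i}$ by
\begin{equation}\label{eq:rec}
p_b=1,\qquad(i+1)(i+k)\,p_{i+1}+(b-i)(b-i+1)\,p_i=0\quad(0\leq i<b).
\end{equation}
The coefficients $p_i$ are non-zero and alternate in sign.

Let $\Lambda=M_0\oplus M_1$ be the orthogonal sum of two unimodular symplectic lattices of rank $2$. Let $V$ be the complex representation of $\Sp(\Lambda)$ of highest weight $(a,b)$, viewed as a quotient of the Schur module of $\Lambda_\C$. For a subgroup $M\subset\Lambda$ of rank $2$ there is a natural map
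$$V_M:=\Sym^{k-2}M_\C\otimes(\wedge^2M_\C)^{\otimes b}\longrightarrow V.$$
For $v,w\in\Lambda_\C$ we write $[v,w]\in V$ for the image of $v^{k-2}\otimes(v\wedge w)^b$.

\begin{lm}\label{lm:branch}
The map $V_{M_0}\to V$ is an isomorphism onto the invariants of $\SL(M_1)$. Let $\pr\colon V\to V_{M_0}$ be the equivariant projection. Write $v=v_0+v_1$ and $w=w_0+w_1$, and put $x=\langle v_0,w_0\rangle$ and $y=\langle v_1,w_1\rangle$. If $x\neq0$, then
$$\pr[v,w]=x^{-b}P(x,y)\,[v_0,w_0].$$
\end{lm}

\begin{proof}
Evaluation on $[v,w]$ identifies $V^*$ with a space of polynomials of bidegree $(a,b)$ in $(v,w)$. These are the polynomials which are invariant under $w\mapsto w+tv$ and are killed by the symplectic Laplacian $\Omega_0+\Omega_1$, where $\Omega_i$ is Cayley's operator $\det(\partial_{v_i},\partial_{w_i})$.

The polynomials of bidegree $(a,b)$ which are invariant under both $w\mapsto w+tv$ and $\SL(M_1)$ have the form $\sum_ih_i(v_0)x^iy^{b-i}$, with $h_i$ homogeneous of degree $k-2$. We have
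$$\Omega_0(h(v_0)x^i)=i(i+k-1)h(v_0)x^{i-1},\qquad\Omega_1(y^j)=j(j+1)y^{j-1}.$$
By \eqref{eq:rec}, the harmonic ones are exactly the products $h(v_0)P(x,y)$. Such a product restricts to $h(v_0)x^b$ on $M_0$, and both claims follow.
\end{proof}

\subsection{A Rankin--Cohen bracket}

Put $D=q\frac{d}{dq}$ and $G_2=-\frac1{24}+\sum_{m\geq1}\sigma_1(m)q^m$. The series in the next lemma is a higher Serre derivative in the sense of \cite{KK}.

\begin{lm}\label{lm:RC}
Let $f\in S_k$ be a normalized eigenform. Then
$$F_f=\sum_{i=0}^bp_i\,D^if\,D^{b-i}G_2+\frac{D^{b+1}f}{2(b+1)(b+k)}$$
lies in $S_l$, and it has a non-zero component along every eigenform $F\in S_l$.
\end{lm}

\begin{proof}
Put $Y=-1/(4\pi\operatorname{Im}\tau)$. Let $\delta$ be the Maass--Shimura derivation, which is $D+wY$ in weight $w$. The function $G_2^*=G_2-Y/2$ is modular of weight $2$. From $[\partial_Y,\delta]=w$ we get
$$\partial_Y\delta^if=i(i+k-1)\delta^{i-1}f,\qquad\partial_Y\delta^jG_2^*=j(j+1)\delta^{j-1}G_2^*\qquad(i,j\geq1).$$
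Replace $D$ by $\delta$ and $G_2$ by $G_2^*$ in the definition of $F_f$. The result is modular of weight $l$, and by \eqref{eq:rec} it is killed by $\partial_Y$. It therefore equals its constant term in $Y$, which is $F_f$. So $F_f\in S_l$.

The image under $\delta$ of a rapidly decreasing form is orthogonal to $F$ for the Petersson product. By the Leibniz rule,
$$\langle F_f,F\rangle=\Big(\sum_i(-1)^ip_i\Big)\langle f\,\delta^bG_2^*,F\rangle,$$
and the first factor is non-zero because the $p_i$ alternate in sign.

By the Rankin--Selberg method \cite[Theorem 2]{Shi}, the second factor is a non-zero multiple of the value at $k+b+1$ of the analytically continued convolution series of $f$ and $F$. In the unitary normalization this value is $L(1,f\times F)/\zeta(2)$. Rankin--Selberg $L$-functions do not vanish at $1$ \cite{Sha}, so $\langle F_f,F\rangle\neq0$.
\end{proof}

\section{Abelian surfaces with an elliptic quotient}

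We keep the notation of Section \ref{ss:rep}. The Siegel space $\HH$ parametrizes Hodge structures of weight $1$ on $\Lambda$ polarized by the symplectic form, and $\A_2=[\Sp(\Lambda)\backslash\HH]$. Chains and currents on such quotients have complex coefficients, so they can be defined on a finite \'etale cover by taking invariants.

A \emph{plane of discriminant $d>0$} is a subgroup $M\subset\Lambda$ with a basis $v,w$ such that $\langle v,w\rangle=d$. It need not be saturated. The Hodge structures for which $M$ is a sub-Hodge structure form a totally geodesic divisor $\HH_M\subset\HH$. Along $\HH_M$, the lattice $M$ is the first cohomology of an elliptic curve, and $M\subset\Lambda$ is induced by a homomorphism $\psi$ from the abelian surface to this curve with $\psi\psi^\vee=d$.

The stack of such homomorphisms is finite over $\A_2$, and its restriction to $\M_2\subset\A_2$ is $\B_d$. Pulling back from $\A_1$ and pushing forward to $\A_2$ defines
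$$z_d\colon H^1(\A_1;\Sym^{k-2}\E)(-b-1)\longrightarrow H^3(\A_2;\V_{a,b}).$$
On the $\varrho_{a,b}$-isotypic part of \eqref{eq:weyl}, the map $\bar\beta_d$ is the restriction to $\M_2$ of $z_d\otimes\operatorname{id}$.

Concretely, a closed $1$-form $\varphi$ on $\A_1$ with values in $\Sym^{k-2}\E\otimes(\wedge^2\E)^{\otimes b}$ pulls back to a form $\varphi_M$ on $\HH_M$ with values in $V_M$. The class $z_d(\varphi)$ is represented by the locally finite sum of $V$-valued currents
\begin{equation}\label{eq:current}
\sum_{\operatorname{disc}M=d}[\HH_M]\wedge\varphi_M.
\end{equation}

Fix a normalized eigenform $f=\sum c(m)q^m\in S_k$. We denote by the same letter its Eichler--Shimura form $f(\tau)(\tau v+w)^{k-2}(v\wedge w)^b\,d\tau$, and we abbreviate $z_d=z_d(f)$. For every plane $M'$, the eigenform property reads
\begin{equation}\label{eq:eigen}
\sum_{M\subset M',\ [M':M]=m}f_M=m^bc(m)\,f_{M'}.
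\end{equation}

\subsection{Hecke operators}

For a prime $p$, consider the lattices $p\Lambda\subset\Lambda'\subset\Lambda$ with $\Lambda'/p\Lambda$ Lagrangian. Each of them is unimodular for the form $\langle\ ,\ \rangle/p$. Summing over them, with the coefficients identified through $\Lambda'_\C=\Lambda_\C$, defines an operator $\mathbf T_p$ on $H^3(\A_2;V)$.

\begin{lm}\label{lm:hecke}
With the convention that $z_{d/p}=0$ if $p\nmid d$, we have
$$\mathbf T_pz_d=z_{pd}+p^{l-1}z_{d/p}+p^{b+1}c(p)\,z_d.$$
\end{lm}

\begin{proof}
The class $\mathbf T_pz_d$ is the sum of the currents $[\HH_M]\wedge f_M$ over the planes $M\subset\Lambda$ of discriminant $pd$. Each plane is counted once for every Lagrangian containing its image in $\Lambda/p\Lambda$. This image is isotropic, and the count depends only on its rank.
\begin{center}
\begin{tabular}{c|c|c}
Rank&Lagrangians&Planes containing $M$ with index $p$\\
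\hline
$2$&$1$&$0$\\
$1$&$1+p$&$1$\\
$0$&$1+p+p^2+p^3$&$1+p$
\end{tabular}
\end{center}
So the multiplicity of $M$ is $1$, plus $p$ times the last column, plus $p^3$ if $M\subset p\Lambda$.

The first term gives $z_{pd}$. The second gives $p^{b+1}c(p)z_d$, by \eqref{eq:eigen}. In the third we have $M=pM''$ with $M''$ of discriminant $d/p$, and $f_M=p^{a+b}f_{M''}$. It gives $p^{a+b+3}z_{d/p}=p^{l-1}z_{d/p}$.
\end{proof}

\subsection{A compact cycle}

The divisor $\HH_{M_0}$ is a product $\mathfrak h_0\times\mathfrak h_1$ of upper half planes, and it covers $\A_1\times\A_1$. We would like to integrate over a $1$-cycle in the first factor times the whole second factor. This chain has to be closed up near the cusp.

Choose a primitive vector $\epsilon\in M_1$. Its stabilizer in $\Sp(\Lambda)$ is $J=\SL(M_0)\ltimes U(\Z)$, where $U$ is a Heisenberg group. The centre $Z$ of $U$ lies in $\SL(M_1)$, and $U/Z$ consists of the linear maps from $M_0$ to the line spanned by $\epsilon$.

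Let $\HH_t\subset\HH$ be the hypersurface on which $\epsilon$ has Hodge norm $t$. It is identified with $U(\R)\times\mathfrak h_0$ in such a way that $u\HH_{M_0}\cap\HH_t=uZ(\R)\times\mathfrak h_0$ for $u\in U(\R)$. The quotient $B=[J\backslash\HH_t]$ does not depend on $t$. It is a bundle over $\A_1$ with fibre the nilmanifold
$$\mathcal N=U(\Z)\backslash U(\R).$$
The image of $\HH_{M_0}\cap\HH_t$ is a subbundle $B_0=\A_1\times S^1$, where $S^1=Z(\Z)\backslash Z(\R)$.

Choose a $1$-cycle $\gamma$ on $\A_1$ with coefficients in $V_{M_0}^*$ such that $\int_\gamma f=1$. For small $t$, let $\mathcal F_t$ be the compact part of the second factor $\A_1$ cut off by the horocycle $\|\epsilon\|=t$. By means of $\pr$, the product $\gamma\times\mathcal F_t$ is a $3$-chain in $\A_2$ with coefficients in $V^*$. Its boundary is a multiple of the cycle $\gamma\times S^1$ in $B_0$.

\begin{lm}
The cycle $\gamma\times S^1$ is a boundary in $B$.
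\end{lm}

\begin{proof}
It is enough to show that the map $H^2(B;V)\to H^2(B_0;V_{M_0})$ vanishes. The cohomology of $\mathcal N$ is that of the Lie algebra of $U$. By Kostant's theorem \cite{Kos}, both $H^1(\mathcal N;V)$ and $H^2(\mathcal N;V)$ are isomorphic to $\Sym^{a+1}$ as representations of $\SL(M_0)$.

In particular $H^2(\mathcal N;V)$ has no invariants, so $H^2(B;V)=H^1(\A_1;H^1(\mathcal N;V))$. Our map is then induced by an equivariant map $H^1(\mathcal N;V)\to H^1(S^1;V_{M_0})$. This is a map $\Sym^{a+1}\to\Sym^{a-b}$, and hence it is zero.
\end{proof}

We can therefore choose a chain $\Sigma$ in $B$, independent of $t$, such that
$$\Xi=\gamma\times\mathcal F_t+\Sigma$$
is a cycle. Its class in $H_3(\A_2;V^*)$ does not depend on $t$.

\begin{prop}\label{prop:int}
There are constants $\kappa,\kappa'$ such that for all $d\geq1$
$$\langle z_d,\Xi\rangle=\sum_{m=1}^{d-1}c(m)\,\sigma_1(d-m)\,P(m,d-m)+\kappa\,d^{b+1}c(d)+\kappa'd^bc(d).$$
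\end{prop}

By \eqref{eq:eigen}, the planes with unimodular saturation contribute $d^bc(d)z_1$ to $z_d$, and this only affects $\kappa'$. Let $z_d'$ be the contribution of the remaining planes. Since $f$ is a cusp form, it is cohomologous to a form $\varphi$ with compact support on $\A_1$, and we use $\varphi$ in \eqref{eq:current} to represent $z_d'$. The next two subsections prove the proposition by evaluating this current on the two pieces of $\Xi$, for fixed $d$ and small $t$.

\subsection{The interior contribution}

Let $M$ be a plane occurring in $z_d'$ such that $\HH_M$ meets $\HH_{M_0}$. At a point of intersection, the two projections $M\to M_i$ are non-zero morphisms of Hodge structures. They therefore have positive determinants $m$ and $d-m$. Conversely, any plane with two such projections occurs in $z_d'$, and $\HH_M\cap\HH_{M_0}$ is then the graph of an isomorphism $\mathfrak h_0\to\mathfrak h_1$. The intersection is transverse, because the two divisors are distinct and totally geodesic.

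Fix the image $M'\subset M_0$ of $M$, which has index $m$. The group $\SL(M_1)$ acts freely on the possible maps $M'\to M_1$ of determinant $d-m$, with $\sigma_1(d-m)$ orbits. Each orbit gives one point in the second factor $\A_1$ over each point of $\gamma$. For small $t$, all these points lie in the interior of $\mathcal F_t$.

By Lemma \ref{lm:branch} we have $\pr\varphi_M=m^{-b}P(m,d-m)\varphi_{M'}$ along the graph. By \eqref{eq:eigen}, the sum $\sum_{M'}\varphi_{M'}$ is cohomologous to $m^bc(m)f$. So the value of the current on $\gamma\times\mathcal F_t$ is
$$\sum_{m=1}^{d-1}c(m)\,\sigma_1(d-m)\,P(m,d-m).$$

\subsection{The contribution near the cusp}

On the support of $\varphi_M$, the lattice $M$ has a basis whose Hodge norms are bounded in terms of $d$ and $\varphi$. We have $|\langle v,\epsilon\rangle|\leq\|v\|\,\|\epsilon\|$, and the left side is an integer. So for small $t$ only the planes $M\subset\epsilon^\perp=M_0\oplus\Z\epsilon$ contribute on $\HH_t$.

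Such a plane is the graph of a homomorphism $M'\to\Z\epsilon$, where $M'\subset M_0$ has index $d$. Thus $M=uM'$ for some $u\in U(\R)$, with $\HH_M=u\HH_{M_0}$ and $\varphi_M=u\,\varphi_{M'}$. For a given $M'$ these planes form $d$ orbits under $U(\Z)$. One orbit has unimodular saturation. Each of the other $d-1$ cuts out a circle in $\mathcal N$ disjoint from $S^1$. Hence $z_d'$ defines a class in $H^3(B,B_0;V)$, and we have to evaluate this class on $\Sigma$.

Suppose that the image of $u$ in $(U/Z)(\R)\cong\R^2$ is not a lattice point, and let $\xi\in V^Z$. The line $uZ(\R)$ with the constant section $\xi$ descends to a cycle in $\mathcal N\setminus S^1$, with a dual class
$$\theta_u(\xi)\in H^2(\mathcal N,S^1;V).$$
This class is locally constant in $u$. Since $\R^2\setminus\Z^2$ is connected, $\theta=\theta_u$ is independent of $u$. For $n\in U(\Z)$, the pairs $(u,\xi)$ and $(nu,n\xi)$ give the same cycle. So $\theta$ is invariant under $U(\Z)$, and by Zariski density it is invariant under $U(\R)$.

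It follows that all $d-1$ circles induce the same map $\xi\mapsto\theta(u\xi)=\theta(\xi)$ on $V_{M_0}$. The class of $z_d'$ lies in the subspace $H^1(\A_1;H^2(\mathcal N,S^1;V))$ of $H^3(B,B_0;V)$, and by \eqref{eq:eigen} it equals
$$(d-1)\,d^bc(d)\,\theta_*f.$$
The value of $\theta_*f$ on $\Sigma$ is independent of $d$. This proves Proposition \ref{prop:int}. \qed

\subsection{The generating series}

\begin{prop}\label{prop:ind}
The classes $z_1,\dots,z_{s_l}$ are linearly independent.
\end{prop}

\begin{proof}
Let $\mathcal S$ be the space of all series $\sum_{d\geq1}\langle z_d,\Xi'\rangle q^d$ with $\Xi'\in H_3(\A_2;V^*)$. It has finite dimension. By Lemma \ref{lm:hecke}, it is stable under the formal Hecke operators of weight $l$,
$$T_p\sum x_dq^d=\sum(x_{pd}+p^{l-1}x_{d/p})q^d.$$
By Proposition \ref{prop:int}, it contains a series
$$F_f+\kappa_1D^{b+1}f+\kappa_2D^bf.$$
Since $l=k+2(b+1)$, the series $D^{b+1}f$ is an eigenvector of every $T_p$. Together with Lemma \ref{lm:RC}, this shows that $\kappa_2D^bf$ generates a finite-dimensional module over $\C[T_2]$.

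We claim that $\kappa_2=0$. The coefficients of $q^{2^j}$ in $D^bf$ have the generating function
$$h(x)=\frac1{1-2^bc(2)x+2^{l-3}x^2}.$$
On such generating functions, $T_2$ acts by $h\mapsto(h-h(0))/x+2^{l-1}xh$. We find $T_2h\sim3/x$ as $x\to\infty$, and every further application of $T_2$ raises the order of growth by one. So the $T_2^jh$ are linearly independent, which proves the claim.

A simultaneous eigenvector of the $T_p$ with leading term $q$ is determined by its eigenvalues, and $D^{b+1}f$ is not a modular form. Its eigenvalues therefore differ from those of every eigenform in $S_l$. By Lemma \ref{lm:RC}, we conclude that $S_l\subset\mathcal S$. The first $s_l$ Fourier coefficients are linearly independent functionals on $S_l$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
We treat the summands of \eqref{eq:weyl} separately. So let $a+b=N$ and $s=s_l$.

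We first show that $\sum_{d=1}^sz_d\colon\mathsf S_k^{\oplus s}\to H^3(\A_2;\V_{a,b})$ is injective. The correspondences are defined over $\Q$, so with $\overline\Q_\ell$-coefficients the kernel is stable under Galois. Now $\mathsf S_k\otimes\overline\Q_\ell$ is the sum of the representations $\rho_f$ attached to the eigenforms of weight $k$ \cite{Del69}. These are irreducible \cite{Rib} and pairwise non-isomorphic. A non-zero kernel would therefore contain $\rho_f\otimes(x_1,\dots,x_s)$ for some $f$ and some non-zero vector $(x_d)$. After identifying $\overline\Q_\ell$ with $\C$, this contradicts Proposition \ref{prop:ind}.

The complement of $\M_2$ in $\A_2$ is the smooth divisor $[(\A_1\times\A_1)/\mathfrak S_2]$. By the K\"unneth formula and Lemma \ref{lm:branch}, its first cohomology with coefficients in $\V_{a,b}$ is $H^1(\A_1;\Sym^{k-2}\E)(-b)$. The Gysin sequence then shows that the kernel of
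$$H^3(\A_2;\V_{a,b})\longrightarrow H^3(\M_2;\V_{a,b})$$
is the image of $z_1$. By strictness, the pure part of this kernel is $z_1(\mathsf S_k)$. Hence $\sum_{d=2}^sz_d$ remains injective after restriction to $\M_2$.
\end{proof}

\section{Irreducible curves with $g-2$ nodes}

Put $r=g-2$ and $N=n+2r$. Let $\mathcal U\subset\overline\M_{g,n}$ be the open substack of irreducible curves. We label the points of $\M_{2,N}$ as $x_1,\dots,x_n,y_1,y_1',\dots,y_r,y_r'$. Identifying $y_i$ with $y_i'$ gives a map
$$\zeta\colon\M_{2,N}\longrightarrow\mathcal U.$$
Let $\mathcal T\to\M_{2,N}$ be the torus bundle which records a non-zero tangent vector at each of the $N$ points. The tangent vectors at $y_i$ and $y_i'$ determine a direction in which to smooth the $i$th node. So plumbing gives a continuous map
$$\gl\colon\mathcal T\longrightarrow\M_{g,n}$$
which is homotopic in $\mathcal U$ to the composition $\mathcal T\to\M_{2,N}\to\mathcal U$.

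\subsection{Pure classes in genus $2$}

Let $\mathcal C^N\to\M_2$ be the $N$th fibre power of the universal curve. We write $R^j$ for the cohomology sheaves of its fibres and $L^\bullet$ for the Leray filtration. The Leray spectral sequence degenerates. Moreover $L^4=0$, because the coarse space of $\M_2$ is affine of dimension $3$. Hence
$$L^3H^j(\mathcal C^N;\Q)=H^3(\M_2;R^{j-3}).$$

\begin{lm}\label{lm:odd}
If $j$ is odd, the pure part of $H^j(\mathcal C^N;\Q)$ is contained in $L^3$.
\end{lm}

\begin{proof}
The hyperelliptic involution acts by $-1$ on $R^{j-i}$ for even $i$. So the only graded pieces of the Leray filtration which can be non-zero are $H^1(\M_2;R^{j-1})$ and $H^3(\M_2;R^{j-3})$. By \eqref{eq:pure}, the pure part of the first one comes from $\A_2$. Every symplectic local system on $\A_2$ has trivial first cohomology, see \cite{Pet}.
\end{proof}

Since $N$ is even, a pure class $\Psi\in H^{N+3}(\mathcal C^N;\Q)$ lies in $H^3(\M_2;R^N)$. The K\"unneth projection onto multidegree $(1,\dots,1)$ gives a map $R^N\to\V^{\otimes N}\to\V^{\langle N\rangle}$. We denote the image of $\Psi$ by $\overline\Psi\in H^3(\M_2;\V^{\langle N\rangle})$.

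\begin{lm}\label{lm:framed}
If a pure class $\Psi\in H^{N+3}(\mathcal C^N;\Q)$ pulls back to zero on $\mathcal T$, then $\overline\Psi=0$. Moreover, the pure part of $H^2(\mathcal T;\Q)$ is zero.
\end{lm}

\begin{proof}
Consider the vector bundle on $\mathcal C^N$ which is the sum of the $N$ relative tangent lines. The space $\mathcal T$ is the complement in this bundle of a union of smooth divisors, namely the preimages of the diagonals and the loci where one of the vectors is zero. Up to sign, their classes are the diagonal classes $\Delta_{ij}$ and the relative canonical classes $K_i$. The cohomology of $\mathcal C^N$ surjects onto that of each of these divisors. By \eqref{eq:pure} and the projection formula,
$$\Psi=\sum_{i<j}\Delta_{ij}\,\alpha_{ij}+\sum_iK_i\,\alpha_i$$
for pure classes $\alpha_{ij},\alpha_i$ of degree $N+1$.

By Lemma \ref{lm:odd}, these classes lie in $H^3(\M_2;R^{N-2})$. Multiplication by $\Delta_{ij}$ or $K_i$ on this group is induced by fibrewise multiplication $R^{N-2}\to R^N$. A fibrewise multiple of $K_i$ has no component of multidegree $(1,\dots,1)$. For a multiple of $\Delta_{ij}$, this component is an insertion of $\omega$. So $\overline\Psi=0$.

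For the second claim, $H^2(\M_2;\Q)$ and $H^1(\M_2;R^1)$ vanish. Hence $H^2(\mathcal C^N;\Q)=H^0(\M_2;R^2)$ is spanned by the $\Delta_{ij}$ and the $K_i$. These classes vanish on $\mathcal T$, and we conclude by \eqref{eq:pure}.
\end{proof}

\subsection{Extending the classes}

Let $\B_d'$ be the stack of degree $d$ maps $\pi\colon C\to G$, where $C$ is a pointed curve in $\mathcal U$ and $G$ is a smooth curve of genus $1$. The formula for $\ev$ makes sense on $\B_d'$, with $K_C$ the class of the dualizing sheaf.

\begin{lm}\label{lm:smooth}
The stack $\B_d'$ is smooth, and $\nu\colon\B_d'\to\mathcal U$ is transverse to $\zeta$. The map $(\nu,\ev)\colon\B_d'\to\mathcal U\times\mathcal E^n$ is proper.
\end{lm}

\begin{proof}
The obstruction to deforming $\pi$ along given deformations of $C$ and $G$ lies in $H^1(C,\pi^*T_G)$. Since $C$ is irreducible and $\pi$ is not constant, the map of sheaves $T_C\to\pi^*T_G$ has a cokernel of finite length. So $H^1(C,T_C)\to H^1(C,\pi^*T_G)$ is surjective. Every obstruction can thus be removed by changing the deformation of $C$ by a locally trivial one. Hence $\B_d'$ is locally smooth over the space of smoothing parameters of the nodes, which gives the first two claims.

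Properness follows from that of the space of stable maps. A smooth curve of genus $1$ contains no rational curve, so the domain of a limiting stable map is itself a stable pointed curve.
\end{proof}

Let $f\in\mathsf H_n$. Being cuspidal, it lifts to a class $f_c\in H_c^{n+1}(\mathcal E^n;\Q)$. We multiply the class of $\B_d'$ in $\mathcal U\times\mathcal E^n$ by $f_c$ and integrate over $\mathcal E^n$. This gives a class
$$\Phi_d(f)\in H^{2g+n-1}(\mathcal U;\Q)=H^{N+3}(\mathcal U;\Q).$$
By \eqref{eq:ev}, its restriction to $\M_{g,n}$ is $\iota\beta_d(f)$.

\subsection{Restriction to the stratum}

\begin{lm}\label{lm:res}
The class $\zeta^*\Phi_d(f)$ is the restriction to $\M_{2,N}$ of a pure class $\Psi_d(f)$ on $\mathcal C^N$, and
$$\overline{\Psi_d(f)}=\pm(2g-2)^n\,\bar\beta_d(f\otimes\omega^{\otimes r}),$$
with a sign independent of $d$ and $f$.
\end{lm}

\begin{proof}
In this proof $\B_d$ refers to genus $2$. A map from a nodal curve is the same as a map from its normalization which agrees on the two branches at each node. So the pullback of $\B_d'$ along $\zeta$ is the closed substack of $\B_d\times_{\M_2}\M_{2,N}$ on which all the maps
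$$\mu_i=\Nm(y_i-y_i')\colon\ \B_d\times_{\M_2}\mathcal C^N\longrightarrow\mathcal E$$
vanish. By Lemma \ref{lm:smooth} it is smooth of codimension $r$. Its class is therefore $\prod_i\mu_i^*[0]$, where $[0]$ is the class of the zero section.

On this substack the components of $\ev$ are
$$\ev_j=\Nm\Big((2g-2)x_j-K_C-\sum_i(y_i+y_i')\Big),$$
where $C$ is now the curve of genus $2$. This formula is defined on all of $\B_d\times_{\M_2}\mathcal C^N$. By transversality, $\zeta^*\Phi_d(f)$ is the restriction of
$$\Psi_d(f)=\nu_*\Big(\ev^*f\cdot\prod_i\mu_i^*[0]\Big).$$
This class is pure, because $f$ is pure and $\nu\colon\B_d\to\M_2$ is finite.

The class $f$ lies in the first step of the Leray filtration over $\A_1$, and $\nu_*$ raises the filtration by two. So $\Psi_d(f)\in H^3(\M_2;R^N)$ can be computed from the induced maps on the cohomology of the fibres.

On a fibre, $\ev_j^*$ sends a class $h$ of degree one to $(2g-2)\pi^*h$ in the factor $x_j$, plus terms in the factors $y_i$ and $y_i'$. Only the first term contributes to multidegree $(1,\dots,1)$, since no other factor of the product involves $x_j$. The component of $\mu_i^*[0]$ of bidegree $(1,1)$ in $(y_i,y_i')$ is $\pm\pi^*\omega$. This gives the formula.
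\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nodes}]
Put $\alpha=\sum_d\iota\beta_d(f_d)$. We claim that $\gl^*\alpha=0$ under either hypothesis. This is clear if $\alpha=0$.

If instead $\sum_d\bar\beta_d(f_d)=0$, then by semisimplicity $\sum_d\beta_d(f_d)$ is a sum of classes obtained by inserting $\omega$. Since $\iota$ is multiplicative, $\alpha$ lies in the ideal generated by the pure part of $H^2(\M_{g,n};\Q)$. A pure class of degree $2$ extends to a pure class on $\mathcal U$, so its image under $\gl^*$ is a pure class on $\mathcal T$. This image vanishes by Lemma \ref{lm:framed}, and the claim follows.

The class $\alpha$ extends to $\sum_d\Phi_d(f_d)$ on $\mathcal U$. By Lemma \ref{lm:res}, $\gl^*\alpha$ is therefore the pullback to $\mathcal T$ of the pure class $\Psi=\sum_d\Psi_d(f_d)$. Lemma \ref{lm:framed} gives $\overline\Psi=0$, which by Lemma \ref{lm:res} is the assertion.
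\end{proof}

\begin{thebibliography}{Tom07}

\bibitem[ACC+]{ACC} V. Arena, S. Canning, E. Clader, R. Haburcak, A. Q. Li, S. C. Mok and C. Tamborini, \emph{Holomorphic forms and non-tautological cycles on moduli spaces of curves}, arXiv:2402.03874.

\bibitem[BFG]{BFG} J. Bergstr\"om, C. Faber and G. van der Geer, \emph{Siegel modular forms of degree three and the cohomology of local systems}, Selecta Math. 20 (2014).

\bibitem[BT]{BT} J. Bergstr\"om and O. Tommasi, \emph{The rational cohomology of $\overline{\mathcal M}_4$}, Math. Ann. 338 (2007).

\bibitem[BW]{BW} J. Bergstr\"om and T. Wennink, \emph{Deligne's weight spectral sequence and tautological cohomology of the moduli space of curves}, arXiv:2603.26962.

\bibitem[BS]{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[CLP]{CLP} S. Canning, H. Larson and S. Payne, \emph{Extensions of tautological rings and motivic structures in the cohomology of $\overline{\mathcal M}_{g,n}$}, Forum Math. Pi 12 (2024).

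\bibitem[Del69]{Del69} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, exp. 355 (1969).

\bibitem[Del74]{Del74} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).

\bibitem[DM]{DM} C. Deninger and J. Murre, \emph{Motivic decomposition of abelian schemes and the Fourier transform}, J. Reine Angew. Math. 422 (1991).

\bibitem[FM]{FM} J. Funke and J. Millson, \emph{The geometric theta correspondence for Hilbert modular surfaces}, Duke Math. J. 163 (2014).

\bibitem[GGI]{GGI} L. Garc\'ia, F. Greer and A. Iribar L\'opez, \emph{Symplectic Noether--Lefschetz modularity}, arXiv:2611.37860.

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).

\bibitem[HZ]{HZ} F. Hirzebruch and D. Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. 36 (1976).

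\bibitem[KK]{KK} M. Kaneko and M. Koike, \emph{On extremal quasimodular forms}, Kyushu J. Math. 60 (2006).

\bibitem[Kos]{Kos} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).

\bibitem[Lem]{Lem} F. Lemma, \emph{Algebraic cycles and residues of degree $8$ $L$-functions of $\mathrm{GSp}(4)\times\mathrm{GL}(2)$}, Int. Math. Res. Not. (2020).

\bibitem[Lia]{Lia} C. Lian, \emph{Non-tautological Hurwitz cycles}, arXiv:2101.11050.

\bibitem[Loo]{Loo} E. Looijenga, \emph{Cohomology of $\mathcal M_3$ and $\mathcal M_3^1$}, Contemp. Math. 150 (1993).

\bibitem[MW]{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[PW]{PW} S. Payne and T. Willwacher, \emph{Weight $11$ compactly supported cohomology of moduli spaces of curves}, Int. Math. Res. Not. (2024).

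\bibitem[Pet]{Pet} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem[Rib]{Rib} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601 (1977).

\bibitem[Sha]{Sha} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[Shi]{Shi} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976).

\bibitem[Swe]{Swe} N. Sweeting, \emph{Tate classes and endoscopy for $\mathrm{GSp}_4$ over totally real fields}, arXiv:2211.10838.

\bibitem[Tom05]{Tom} O. Tommasi, \emph{Rational cohomology of the moduli space of genus $4$ curves}, Compos. Math. 141 (2005).

\bibitem[Tom07]{Tom07} O. Tommasi, \emph{Rational cohomology of $\mathcal M_{3,2}$}, Compos. Math. 143 (2007).

\bibitem[WZ]{WZ} Y. M. Wong and A. Zheng, \emph{Rational cohomology of $\mathcal M_{4,1}$}, arXiv preprint (2024).

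\bibitem[Yos]{Yos} H. Yoshida, \emph{Siegel's modular forms and the arithmetic of quadratic forms}, Invent. Math. 60 (1980).

\bibitem[vZ]{vZ} J. van Zelm, \emph{Nontautological bielliptic cycles}, Pacific J. Math. 294 (2018).

\end{thebibliography}

\end{document}
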